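\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\TV{\hbox{Tot.Var.}}
\def\R{\mathbb R}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\E{{\cal E}}
\def\endproof{\hfill$\square$\medskip}
\begin{document}
\title{\bf Global BV Solutions to the p-system\\
with Large Data and Non-convex Pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the p-system with a decreasing pressure which need not be convex.
Assume that the reciprocal of the wave speed is concave, and that the integral of the
wave speed diverges at both ends of its domain. We prove that every BV initial datum,
of any amplitude and any total variation, yields a global weak solution. Its total
variation is bounded uniformly in time, and its shocks satisfy the Wendroff--Liu
admissibility condition. Genuine nonlinearity may fail, and shocks of any strength may
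cross the inflection point. The result applies to shear waves in Gent's model of rubber.
For a general hardening law, such as the cubic one, it applies to data of arbitrary
total variation with values in a fixed, explicit region.
\end{abstract}

\section{Introduction}

Strictly hyperbolic systems of conservation laws have global BV solutions when the
data have small total variation, with or without genuine nonlinearity \cite{BB,G,L}.
For large data, uniform BV bounds are known only in a few cases. Apart from Temple
systems \cite{T}, the main example is the p-system
\begin{equation}\label{ps}
\left\{\begin{array}{rl} v_t-u_x&=~0\,,\\ u_t+p(v)_x&=~0\,,\end{array}\right.
\qquad\qquad (v,u)(0,x)=(\bar v,\bar u)(x),
\end{equation}
for special pressure laws. Throughout, $p$ is a $C^2$ function on an open interval $I$,
with $p'<0$. Fixing $v_0\in I$, we write
$$c(v)=\sqrt{-p'(v)}\,,\qquad\qquad h(v)=\int_{v_0}^v c(\xi)\,d\xi\,.$$

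When $p''>0$, the reach of wave interaction estimates is well understood.
Nishida \cite{N} obtained global solutions with large data for $p=1/v$, and Bakhvalov
\cite{B} for the convex pressures satisfying
\begin{equation}\label{bak}3\,(p'')^2~\le~2\,p'\,p'''.\end{equation}
If (\ref{bak}) fails, the examples of Bressan, Chen and Zhang \cite{BCZ}, extended in
\cite{BCZZ,BCZ2}, show that a suitable ordering of exact interactions makes the total
variation of approximate solutions unbounded; see also \cite{CJ}. The BV existence
results for such pressures restrict the oscillation or the variation of the data
\cite{Ch,DP1,GL,NS}.

All of these results on large data use genuine nonlinearity. They do not cover the second
classical instance of (\ref{ps}), shear motions of an elastic solid. There $v$ is the
strain, $u$ is the velocity, and the stress $-p(v)$ is an odd function. Thus $p$ has an
inflection point at the rest state. For hardening materials, DiPerna \cite{DP2}
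constructed bounded solutions with large data by compensated compactness, a method which
gives no bound on the variation. This leads to the following question.

\begin{itemize}
\item[{\bf (Q)}] {\it Let $p$ have an inflection point. Can the system (\ref{ps}) have global
admissible solutions, with uniformly bounded variation, for all BV initial data?}
\end{itemize}

We show that it can. Indeed, the inequality (\ref{bak}) yields BV bounds with no
assumption on the sign of $p''$. To state the result, set
\begin{equation}\label{S}
S(a,b)=\sqrt{\frac{p(a)-p(b)}{b-a}}\,,\qquad\qquad S(a,a)=c(a).
\end{equation}
By the Rankine--Hugoniot equations, a jump with speed $\lambda$ satisfies
$\lambda=\pm S(v_-,v_+)$ and $u_+-u_-=-\lambda(v_+-v_-)$. The state {\it ahead} of the
jump is the left one if $\lambda<0$, and the right one if $\lambda>0$. A jump with $v=a$
ahead and $v=b$ behind is {\it admissible}, in the sense of Wendroff \cite{W} and Liu
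\cite{L}, if
\begin{equation}\label{liu}
S(a,\xi)~\le~S(a,b)\qquad\hbox{for all $\xi$ between $a$ and $b$}.
\end{equation}
By an {\it admissible BV solution} we mean a weak solution of (\ref{ps}) with values in a
compact subset of $I\times\R$, of locally bounded variation in $(t,x)$, which satisfies
(\ref{liu}) at ${\cal H}^1$-almost every point of its jump set.

{\bf Theorem 1.} {\it Assume that
\begin{itemize}
\item[{\bf (H1)}] the function $1/c$ is concave on $I$,
\item[{\bf (H2)}] $h(I)=\R$.
\end{itemize}
Let $(\bar v,\bar u)$ have bounded variation, with $\bar v$ taking values in a compact
subset of $I$, and set $V_0=\TV\{h(\bar v)\}+\TV\{\bar u\}$. Then (\ref{ps}) has an
admissible BV solution, defined for all $t\ge0$ and Lipschitz continuous in time with
values in ${\bf L}^1_{loc}$, such that
\begin{equation}\label{main}
\TV\{h(v(t,\cdot))\}\le V_0\,,\qquad \TV\{u(t,\cdot)\}\le M\,V_0
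\qquad\hbox{for all }t\ge 0.
\end{equation}
Here $M=\max_K c/\min_K c$, and $K\subset I$ is the compact interval with
$$h(K)=\big[\inf h(\bar v)-V_0\,,\ \sup h(\bar v)+V_0\big].$$}

For $p\in C^3$ the assumption (H1) is the same as (\ref{bak}), while (H2) ensures that
every Riemann problem can be solved. Both hold for Gent's law \cite{Ge}, $-p(v)=v/(1-v^2)$,
a standard model for rubber which is used in the study of shear shocks in soft solids
\cite{CC}. To our knowledge, Theorem~1 is the first global BV existence result for
arbitrary data for a p-system whose pressure changes convexity.

Near a nondegenerate inflection point of hardening type, (H1) holds automatically. For
such laws one needs a bound on the amplitude, but this bound does not depend on the total
variation.

{\bf Theorem 2.} {\it Assume that $p''(v_0)=0$, and that $1/c$ is concave on an interval
$[v_1,v_2]\subset I$ with $h(v_2)=-h(v_1)=R>0$. Then the conclusions of Theorem~1 hold, with
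$K=[v_1,v_2]$, for all BV data such that $|h(\bar v)|+|\bar u|\le R$.}

The first bound in (\ref{main}) comes from the monotonicity of $\TV\{h(v)\}$ across
interactions. For convex $p$ this is a known form of Nishida's functional, due to Liu; see
\cite{CJ,PRV}. The classical proofs treat shocks and rarefactions separately. Without
convexity a single wave can contain both, and an interaction can turn one into the other.
We use instead a rearrangement argument, which handles any number of incoming waves at once.

A second difficulty is to prove (\ref{liu}) for the limit of the approximate solutions.
For non-convex $p$ this condition does not follow from the energy inequality. For small
data it is obtained from an interaction potential, which is no longer available. We
replace the potential by a new one-parameter family of functionals, which are
non-increasing for data of any size.

Our results do not settle the problem raised in \cite{BCZ} for $p=v^{-\gamma}$ with
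$\gamma>1$, where (H1) fails. We also do not prove uniqueness. Sections 2 to 5 contain the
proof of Theorem~1. Theorem~2 and some examples are treated in Section~6. In the last
section we check that (H1) is necessary for the monotonicity of $\TV\{h(v)\}$.

\section{Wave curves for the p-system}

In Sections 2 to 5 we assume (H1) and (H2). We first recall Wendroff's solution of the
Riemann problem \cite{W}, in a form suited to our estimates.

Since $1/c$ is positive and concave, $c$ and $c^2$ are convex. From
$$S^2(a,b)=\int_0^1c^2\big(a+\theta(b-a)\big)\,d\theta$$
we see that $S\in C^1(I\times I)$ and that $S^2(a,\cdot)$ is convex. Hence
\begin{equation}\label{conv}
S(a,\xi)\le\max\{c(a),S(a,b)\}\qquad\hbox{for $\xi$ between $a$ and $b$}.
\end{equation}
The admissibility condition (\ref{liu}) is therefore equivalent to
\begin{equation}\label{lax} c(a)~\le~S(a,b).\end{equation}
Using (H1) once more we obtain
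\begin{equation}\label{geo}
S^2(a,b)~\le~\int_0^1\left(\frac{1-\theta}{c(a)}+\frac{\theta}{c(b)}\right)^{-2}d\theta
~=~c(a)\,c(b).
\end{equation}

Given $a,b\in I$, let $m=m(a,b)$ be the first point $\xi$, going from $a$ to $b$, at
which $c(\xi)\le S(\xi,b)$. It exists because equality holds at $\xi=b$.
We record two facts.
\begin{itemize}
\item {\it If $m\ne a$, then $c$ decreases strictly from $a$ to $m$, and $c(m)=S(m,b)$.}
Indeed, at a point $\xi$ before $m$, $c^2(\xi)$ exceeds the average of $c^2$ between $\xi$
and $b$. By convexity, the derivative of $c$ at $\xi$ in the direction of $b$ is negative.
The equality at $m$ follows by continuity.
\item {\it One has $c(\xi)\le S(\xi,b)$ for all $\xi$ between $m$ and $b$.}
To fix the ideas, let $m<b$. The function $\psi(\xi)=(b-\xi)(S^2(\xi,b)-c^2(\xi))$ has
derivative $-(b-\xi)(c^2)'(\xi)$, which can change sign only from positive to negative.
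Since $\psi(m)\ge0=\psi(b)$, we have $\psi\ge0$ on $[m,b]$.
\end{itemize}

The {\it wave} with $v=a$ ahead and $v=b$ behind consists of a centered rarefaction from
$a$ to $m$, followed by an admissible shock from $m$ to $b$. Either part may be absent.
It is a 1-wave if it moves to the left and a 2-wave if it moves to the right.
For both families, the jump of $u$ from left to right equals
$$W(a,b)~=~h(m)-h(a)+(b-m)\,S(m,b).$$
We define the {\it strength} of the wave as $|h(b)-h(a)|$, and we define
$\Phi:\R^2\to\R$ by
$$\Phi\big(h(a),h(b)\big)~=~W(a,b).$$

{\bf Lemma 1.} {\it The function $\Phi$ is $C^1$, vanishes on the diagonal, and has the
following properties.
\begin{itemize}
\item[(i)] $1\le-\partial_\alpha\Phi(\alpha,\beta)\le\partial_\beta\Phi(\alpha,\beta)$.
Moreover, $\partial_\beta\Phi\le M$ for $\alpha,\beta\in h(K)$.
\item[(ii)] If $\beta$ lies between $\alpha$ and $\gamma$, then
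$|\Phi(\alpha,\beta)|+|\Phi(\beta,\gamma)|\le|\Phi(\alpha,\gamma)|$.
\item[(iii)] Consider a wave with $h=\alpha$ ahead and $h=\gamma$ behind, and let $\beta$
be a value of $h$ in its rarefaction part. Then
$\Phi(\alpha,\beta')=\Phi(\alpha,\beta)+\Phi(\beta,\beta')$ for all $\beta'$ between
$\beta$ and $\gamma$.
\end{itemize}}

{\bf Proof.} Let $Z(\xi,b)=(b-\xi)S(\xi,b)$. Differentiating $Z^2=(b-\xi)(p(\xi)-p(b))$
gives
\begin{equation}\label{Z}
-\partial_\xi Z=\frac{S^2+c^2(\xi)}{2S}=c(\xi)+\frac{(S-c(\xi))^2}{2S}\,,\qquad\qquad
\partial_bZ=\frac{S^2+c^2(b)}{2S}\,.
\end{equation}
Together with the two facts above, this yields
\begin{equation}\label{W}
W(a,b)=\int_a^b\big(c(\xi)+E(\xi,b)\big)\,d\xi\,,\qquad\quad
E(\xi,b)\doteq\frac{\big[(S(\xi,b)-c(\xi))_+\big]^2}{2S(\xi,b)}\,.
\end{equation}
Since $E$ is $C^1$, so are $W$ and $\Phi$. When (\ref{W}) is differentiated with respect
to $b$, the points before $m$ give no contribution, while between $m$ and $b$ the
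positive part can be dropped. Hence $\partial_bW(a,b)=(\partial_bZ)(m,b)$.
Set $N(z)=\frac12(z+z^{-1})$ and recall that $S(m,b)=c(m)$ when $m\neq a$. We find
\begin{equation}\label{der}
-\partial_\alpha\Phi=N\!\left(\frac{S(m,b)}{c(m)}\right),\qquad\qquad
\partial_\beta\Phi=N\!\left(\frac{c(b)}{S(m,b)}\right).
\end{equation}
By the definition of $m$ and by (\ref{geo}),
$$1~\le~\frac{S(m,b)}{c(m)}~\le~\frac{c(b)}{S(m,b)}\,.$$
For $z\ge1$ the function $N$ is increasing and $1\le N(z)\le z$. This proves (i).

Next, let $b'$ lie between $a$ and $b$. By (\ref{W}),
$$|W(a,b)|-|W(a,b')|-|W(b',b)|~=~
\hbox{sign}(b-a)\int_a^{b'}\big(E(\xi,b)-E(\xi,b')\big)\,d\xi\,.$$
The map $z\mapsto[(z-c(\xi))_+]^2/(2z)$ is nondecreasing, so (\ref{conv}) implies that
$E(\xi,b')\le E(\xi,b)$ whenever $b'$ lies between $\xi$ and $b$. This proves (ii).
If $\xi$ lies before $m(a,b)$, the same inequality shows that $E(\xi,b')=0$ for all such
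$b'$. Then (iii) follows from (\ref{W}).
\endproof

In particular, $\Phi(\alpha,\beta)$ has the sign of $\beta-\alpha$. The key consequence
of (i) is that
\begin{equation}\label{shift}
\tau~\mapsto~\Phi(\alpha+\tau,\beta+\tau)\quad\hbox{is nondecreasing.}
\end{equation}

Consider a Riemann problem with left and right states $U_l,U_r$, and call $h_l,h_r$ the
corresponding values of $h$. It is solved by a 1-wave and a 2-wave. The value $\hat h$ of
$h$ in the middle state is determined by
\begin{equation}\label{RP}
u_r-u_l~=~\Phi(h_l,\hat h)+\Phi(h_r,\hat h).
\end{equation}
Since $\partial_\beta\Phi\ge1$, this equation has a unique solution. The total strength of
the two waves is
$$d(U_l,U_r)~\doteq~|\hat h-h_l|+|\hat h-h_r|.$$
If $\hat h$ lies between $h_l$ and $h_r$, then $d=|h_r-h_l|$. Otherwise the two terms in
(\ref{RP}) have the same sign, and $d\le|u_r-u_l|$. In all cases,
\begin{equation}\label{d}
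d(U_l,U_r)~\le~|h_r-h_l|+|u_r-u_l|.
\end{equation}

\section{Interaction estimates}

A {\it chain} is a finite sequence of states $U_0,\dots,U_k$, listed from left to right,
in which each consecutive pair is joined by a single wave. The two families may occur in
any order. The {\it length} of the chain is the sum of the strengths,
$L=\sum_i|h_i-h_{i-1}|$. An {\it interaction} replaces the chain by the solution of the
Riemann problem $(U_0,U_k)$.

\subsection{The total strength of waves.}

{\bf Lemma 2.} {\it For every chain one has $d(U_0,U_k)\le L$.}

{\bf Proof.} Let $P_i$ and $Q_i$ be the total upward and downward variation of
$h_0,\dots,h_i$, and write $P=P_k$, $Q=Q_k$. Thus $h_i=h_0+P_i-Q_i$ and $L=P+Q$.

We translate the upward steps so that they are stacked on top of each other.
If $h_i>h_{i-1}$, then (\ref{shift}) with $\tau=Q_i=Q_{i-1}$ gives
$$\Phi(h_{i-1},h_i)~\le~\Phi(h_0+P_{i-1},\,h_0+P_i).$$
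If $h_i<h_{i-1}$, then (\ref{shift}) with $\tau=-P_i$ gives
$$\Phi(h_{i-1},h_i)~\ge~\Phi(h_0-Q_{i-1},\,h_0-Q_i).$$
Summing over $i$ and using Lemma 1(ii), we obtain
\begin{equation}\label{stack}
\sum_{h_i>h_{i-1}}\!\!\Phi(h_{i-1},h_i)\le\Phi(h_0,h_0+P),\qquad
\sum_{h_i<h_{i-1}}\!\!\Phi(h_{i-1},h_i)\ge\Phi(h_0,h_0-Q).
\end{equation}
Notice that (\ref{stack}) holds for every finite sequence of real numbers. Now set
$$h^*=h_0+P=h_k+Q,\qquad\qquad h_*=h_0-Q=h_k-P.$$
Let $J_1^\pm$ be the sums of the positive and negative parts of $u_i-u_{i-1}$ over the
1-waves, and let $J_2^\pm$ be the same sums over the 2-waves. The jump $u_i-u_{i-1}$ equals
$\Phi(h_{i-1},h_i)$ for a 1-wave and $\Phi(h_i,h_{i-1})$ for a 2-wave. Applying
(\ref{stack}) to $h_0,\dots,h_k$ and to the reversed sequence, we find
\begin{equation}\label{J}
\begin{array}{ll}
J_1^+\le\Phi(h_0,h^*),\qquad& -J_1^-\ge\Phi(h_0,h_*),\\[2mm]
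J_2^+\le\Phi(h_k,h^*),& -J_2^-\ge\Phi(h_k,h_*).
\end{array}
\end{equation}
Call $F(z)=\Phi(h_0,z)+\Phi(h_k,z)$. By (\ref{RP}) and (\ref{J}),
$$F(h_*)~\le~u_k-u_0~=~F(\hat h)~\le~F(h^*).$$
Since $F$ is strictly increasing, $h_*\le\hat h\le h^*$. The convex function
$z\mapsto|z-h_0|+|z-h_k|$ takes the value $L$ at both $h_*$ and $h^*$. Hence its value at
$\hat h$ is at most $L$.
\endproof

{\bf Remark 1.} The wave speeds play no role in Lemma 2. In contrast with the examples in
\cite{BCZ,BCZZ}, no ordering of the interactions can increase the total strength.

\subsection{A family of interaction functionals.}

We parametrize a chain by the strength $\ell\in[0,L]$ accumulated from the left, and call
$\ell$ the {\it label}. A similar labeling of waves is used for small data in \cite{BM}.
Let $H(\ell)$ be the value of $h$ at the label $\ell$. On the interval occupied by each
wave, $H$ is affine with slope $\pm1$.

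Define a continuous function $\Gamma$ on $[0,L]$ by requiring that $\Gamma(0)=0$ and that,
inside each wave,
\begin{equation}\label{Gam}
\Gamma(\ell)~=~\Gamma(\ell_a)-\big|\Phi\big(H(\ell_a),H(\ell)\big)\big|.
\end{equation}
Here $\ell_a$ is the label of the state ahead of the wave. This is the left endpoint for a
1-wave and the right endpoint for a 2-wave. For $\ell>L$ we set $\Gamma(\ell)=\Gamma(L)$.
Thus $\Gamma$ decreases by $|u_i-u_{i-1}|$ across a 1-wave, and increases by
$|u_i-u_{i-1}|$ across a 2-wave.

From now on we only consider chains with $[h_0-L,\,h_0+L]\subset h(K)$. By Lemma 1(i),
\begin{equation}\label{slope}
\Gamma'\in[-M,-1]\quad\hbox{inside 1-waves},\qquad\qquad
\Gamma'\in[1,M]\quad\hbox{inside 2-waves}.
\end{equation}
A wave can be cut into two waves at any state of its rarefaction part. By Lemma 1(iii),
this does not change $\Gamma$.

{\bf Lemma 3.} {\it Let $\Gamma^-$ and $\Gamma^+$ be the functions (\ref{Gam}) before and
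after an interaction. Write $d=d(U_0,U_k)$ and $\delta=L-d\ge0$. Then
\begin{equation}\label{G1}|\Gamma^+(d)-\Gamma^-(L)|~\le~3M\delta,\end{equation}
\begin{equation}\label{G2}
\Gamma^+(\ell)~\le~\Gamma^-(\ell)+5M\delta\qquad\hbox{for all }\ell\in[0,d].
\end{equation}}

{\bf Proof.} We keep the notation of Lemma 2. Choose $\ve_1,\ve_2\in\{-1,1\}$ such that
$\ve_1(\hat h-h_0)\ge0$ and $\ve_2(\hat h-h_k)\ge0$. We call an incoming $j$-wave
{\it adverse} if its jump in $u$ has sign $-\ve_j$.

STEP 1. We claim that
\begin{equation}\label{adv}
\sum_{\rm adverse}|u_i-u_{i-1}|~\le~M\delta.
\end{equation}
If $\ve_1=\ve_2=1$, then $d=2\hat h-h_0-h_k$ and $L=2h^*-h_0-h_k$. Thus
$h^*-\hat h=\delta/2$. By (\ref{J}), the sum in (\ref{adv}) is
$$J_1^-+J_2^-~=~J_1^++J_2^+-F(\hat h)~\le~F(h^*)-F(\hat h)~\le~M\delta.$$
If $\ve_1=1$ and $\ve_2=-1$, then $d=h_k-h_0=P-Q$, so $Q=\delta/2$. The adverse waves of
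both families are the downward steps, and the sum is at most $MQ$. The two cases with
$\ve_1=-1$ are symmetric, with $h_*$ and $P$ in place of $h^*$ and $Q$.

STEP 2. Set $J_j=J_j^+-J_j^-$. By (\ref{adv}),
$$\big|\Gamma^-(L)-(\ve_2J_2-\ve_1J_1)\big|\le2M\delta,\qquad\qquad
\Gamma^+(d)=\ve_2\Phi(h_k,\hat h)-\ve_1\Phi(h_0,\hat h).$$
The two numbers $J_1-\Phi(h_0,\hat h)$ and $J_2-\Phi(h_k,\hat h)$ have sum zero. If
$\ve_1=-\ve_2$, this already proves (\ref{G1}). If $\ve_1=\ve_2=1$, then by (\ref{J}) both
numbers are at most $M(h^*-\hat h)=M\delta/2$. Hence both have absolute value at most
$M\delta/2$, and (\ref{G1}) follows. The case $\ve_1=\ve_2=-1$ is symmetric.

STEP 3. Let $0\le\ell\le|\hat h-h_0|$, so that
$\Gamma^+(\ell)=-|\Phi(h_0,h_0+\ve_1\ell)|$. Truncate the incoming sequence
$h_0,h_1,\dots$ at the label $\ell$, so that its last term is $H(\ell)$. Since $\Gamma^-$
increases inside 2-waves, $-\Gamma^-(\ell)$ is at most the sum of $|\Phi|$ over the steps of
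the truncated sequence which belong to 1-waves. The adverse steps contribute at most
$M\delta$. The truncated sequence has total variation $\ell$, so by (\ref{stack}) the other
steps contribute at most $|\Phi(h_0,h_0+\ve_1\ell)|$. Therefore
$$\Gamma^+(\ell)\le\Gamma^-(\ell)+M\delta.$$

The remaining labels have the form $\ell=d-\ell'$, with $0\le\ell'\le|\hat h-h_k|$. The
same argument, read from right to left, gives
$$\Gamma^-(L)-\Gamma^-(L-\ell')~\le~|\Phi(h_k,h_k+\ve_2\ell')|+M\delta
~=~\Gamma^+(d)-\Gamma^+(\ell)+M\delta.$$
Since $L-\ell'=\ell+\delta$, from (\ref{G1}) and (\ref{slope}) we conclude that
$$\Gamma^+(\ell)~\le~\Gamma^-(\ell+\delta)+4M\delta~\le~\Gamma^-(\ell)+5M\delta.$$
\endproof

\section{Construction of a BV solution}

We use Glimm's scheme \cite{G}. All functions of bounded variation are taken right
continuous in $x$.

STEP 1. Let $\Lambda=\max_Kc$. For $\nu\ge1$ set $\Delta x=1/\nu$,
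$\Delta t=\Delta x/(3\Lambda)$, $t_n=n\Delta t$, and
$I_j=[\,j\Delta x,(j+1)\Delta x[\,$. Let $\theta_1,\theta_2,\dots$ be independent and
uniformly distributed in $]0,1[\,$, and put $x_{n,j}=(j+\theta_n)\Delta x$.

At $t=0$, let $U^\nu=(v^\nu,u^\nu)$ be equal to $(\bar v,\bar u)(j\Delta x)$ on $I_j$ for
$|j|\le\nu^2$, and extend it by constants to the two remaining half lines without further
jumps. For $t_{n-1}<t<t_n$ we solve the Riemann problems at the mesh points exactly. We then
restart with
$$U^\nu(t_n,x)=U^\nu(t_n-,x_{n,j}),\qquad x\in I_j\,.$$

Between two restarting times, the waves in $U^\nu(t,\cdot)$ form a chain. Call $V^\nu(t)$
its length and $\Gamma^\nu(t,\cdot)$ the function (\ref{Gam}). Both are constant in time
on each open strip. At time $t_n$ the sampling points cut this chain into consecutive
subchains, and each subchain undergoes an interaction. By Lemma 2 and (\ref{d}),
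$$V^\nu(0+)\le V_0\,,\qquad\qquad
\delta_n\doteq V^\nu(t_n-)-V^\nu(t_n+)\ge0\,.$$
The leftmost state never changes. By induction on $n$, the values of $v^\nu$ thus remain in
$K$, and every subchain satisfies the restriction stated before (\ref{slope}). All speeds are
at most $\Lambda$, so waves from different mesh points do not meet within a strip.
Hence $U^\nu$ is defined for all $t\ge0$ and satisfies (\ref{main}). Moreover
$\sum_n\delta_n\le V_0$, and
\begin{equation}\label{Lip}
\|U^\nu(t)-U^\nu(t')\|_{{\bf L}^1}~\le~C\,(|t-t'|+\Delta t).
\end{equation}

STEP 2. We claim that, for every $\ell\ge0$,
\begin{equation}\label{mono}
t~\mapsto~\Gamma^\nu(t,\ell)+5M\,V^\nu(t)\qquad\hbox{is non-increasing.}
\end{equation}
Indeed, at time $t_n$ let us perform the interactions one at a time. Consider one which
reduces the length by $\delta$. For labels before the subchain, $\Gamma^\nu$ does not change.
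For labels in the outgoing waves we use (\ref{G2}). For larger labels, by (\ref{G1}) the new
value at $\ell$ differs by at most $3M\delta$ from the old value at $\ell+\delta$. It thus
differs by at most $4M\delta$ from the old value at $\ell$. This proves (\ref{mono}).
Since $|\Gamma^\nu|\le MV_0$, it follows that
\begin{equation}\label{TVG}
\sum_{n\ge1}\big|\Gamma^\nu(t_n+,\ell)-\Gamma^\nu(t_n-,\ell)\big|~\le~12MV_0\,.
\end{equation}

On the open strips we now define
$$D^\nu(t,x)=\TV\big\{h(v^\nu(t,\cdot))\,;\ ]-\infty,x]\big\},\qquad\quad
g^\nu_\ell(t,x)=\Gamma^\nu\big(t,\min\{D^\nu(t,x),\ell\}\big).$$
The total variation of $g^\nu_\ell(t,\cdot)$ is at most $MV_0$. Both $D^\nu(t_n+,\cdot)$ and
$g_\ell^\nu(t_n+,\cdot)$ are constant inside each cell.

Let $D^\pm=D^\nu(t_n\pm,x_{n,j})$. Summing over the subchains to the left of $x_{n,j}$, we
obtain
\begin{equation}\label{Dpm}
0\le D^--D^+\le\delta_n\,,\qquad\qquad
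\big|\Gamma^\nu(t_n+,D^+)-\Gamma^\nu(t_n-,D^-)\big|\le3M\delta_n\,.
\end{equation}
Considering separately the cases $\ell\ge D^-$, $D^+<\ell<D^-$, and $\ell\le D^+$, we see
that the jump of $g^\nu_\ell$ at the point $(t_n,x_{n,j})$ has size at most
$$4M\delta_n+\big|\Gamma^\nu(t_n+,\ell)-\Gamma^\nu(t_n-,\ell)\big|.$$
By (\ref{TVG}),
\begin{equation}\label{gj}
\sum_{n\ge1}\ \sup_j\big|g^\nu_\ell(t_n+,x_{n,j})-g^\nu_\ell(t_n-,x_{n,j})\big|
~\le~16MV_0\,.
\end{equation}

STEP 3. Let $f^\nu$ be one of the functions $v^\nu$, $u^\nu$, or $g^\nu_\ell$ with $\ell$
rational. For $\vp\in C_c([0,\infty[\times\R)$, define the sampling error
$$\E^\nu(f,\vp)=\sum_{n\ge1}\sum_j\int_{I_j}
\big[f^\nu(t_n-,x_{n,j})-f^\nu(t_n-,x)\big]\,\vp(t_n,x)\,dx\,.$$
We recall Glimm's argument. The function $f^\nu(t_n-,\cdot)$ has uniformly bounded
variation and depends only on $\theta_1,\dots,\theta_{n-1}$. If $\vp\in C^1_c$, replacing
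$\vp(t_n,x)$ by $\vp(t_n,j\Delta x)$ changes $\E^\nu$ by ${\cal O}(\Delta x)$. After this
change, $\E^\nu$ is a sum of ${\cal O}(1/\Delta x)$ martingale differences, each of size
${\cal O}(\Delta x)$. Hence $\E^\nu\to0$ in mean square.

Moreover, $|\E^\nu(f,\vp)|\le C_T\|\vp\|_\infty$ if $\vp$ vanishes for $t\ge T$. By a
diagonal argument and by density, we can fix a sequence $(\theta_n)$ and a subsequence of
$\nu$ such that
\begin{equation}\label{err}
\E^\nu(f,\vp)\to0\qquad\hbox{for all the above $f$ and all }\vp\in C_c\,.
\end{equation}

By (\ref{main}), (\ref{Lip}) and Helly's theorem, along a further subsequence
$U^\nu(t)\to U(t)$ in ${\bf L}^1_{loc}$ for every $t\ge0$. The limit $U=(v,u)$ is Lipschitz
continuous in time and satisfies (\ref{main}). Since $U^\nu$ is an exact solution on each
strip, (\ref{err}) with $f=v,u$ shows that $U$ is a weak solution of (\ref{ps}).

Finally, $|\partial_tD^\nu|\le\Lambda\,\partial_xD^\nu$ on each strip. By (\ref{Dpm}), the
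jump of $D^\nu$ at time $t_n$ has norm at most $V_0\Delta x+2r\delta_n$ in
${\bf L}^1([-r,r])$. Therefore the $D^\nu$ are bounded in $BV_{loc}$. We can thus assume that
\begin{equation}\label{ae}
(U^\nu,D^\nu)\to(U,D)\qquad\hbox{almost everywhere},
\end{equation}
where $D(t,\cdot)$ is nondecreasing.

\section{Admissibility of the shocks}

To complete the proof of Theorem 1 we must check (\ref{lax}) for the jumps of $U$. Each
shock in $U^\nu$ is admissible, but a jump of $U$ may be the limit of a thin layer
containing many waves. The idea is the following. If a jump moving to the left violates
(\ref{lax}), then at the front of this layer all 1-waves drift to the left of it, and all
2-waves drift to the right. By (\ref{slope}), the two families contribute with the same sign
to the flux of $\Gamma^\nu$. This is incompatible with (\ref{gj}).

STEP 1. We use the standard structure of BV functions; see Chapter 1 in \cite{D}. Up to an
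${\cal H}^1$-null set, the jump set of $U$ is covered by countably many $C^1$ curves. By the
Rankine--Hugoniot equations we can take these curves of the form $x=y(t)$. For almost every
$t$ such that $(t,y(t))$ is a jump point, the two traces are $U_\pm(t)=U(t,y(t)\pm)$, with
$v_-\ne v_+$ and $\dot y=\pm S(v_-,v_+)$.

Assume that (\ref{lax}) fails along one of these curves, for a set $\cal T$ of times of
positive measure. We first treat the case where $\dot y<0$ on $\cal T$, so that
$$-c(v_-(t))~<~\dot y(t)~<~0\,,\qquad t\in{\cal T}.$$
Removing a null set, we can assume that for every $t\in\cal T$ the convergence (\ref{ae})
holds for almost every $x$, and that $t$ is not a restarting time for any $\nu$. Setting
$D_\pm(t)=D(t,y(t)\pm)$, we then have
$$D_+(t)-D_-(t)~\ge~|h(v_+(t))-h(v_-(t))|~>~0.$$
After replacing $\cal T$ by a subset of positive measure, there are rational numbers
$0<\kappa\le\min_Kc$ and $\ell_1<\ell_2$ such that, for all $t\in\cal T$,
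\begin{equation}\label{k1}
c(w)+\dot y(t)\ge\kappa\qquad\hbox{whenever }|h(w)-h(v_-(t))|\le\kappa\,,
\end{equation}
\begin{equation}\label{k2}
D_-(t)<\ell_1<\ell_2<\min\big\{D_+(t),\ D_-(t)+\kappa/2\big\}.
\end{equation}

STEP 2. For $0<\ell<V^\nu(t)$, let $X^\nu(t,\ell)=\inf\{x\,;\ D^\nu(t,x)\ge\ell\}$ be the
position of the label $\ell$. Let $\lambda^\nu(t,\ell)$ be the speed of the shock, or of the
ray in a rarefaction, which carries this label. We claim that, for each $t\in\cal T$,
\begin{equation}\label{cl1}
X^\nu(t,\ell)\to y(t)\qquad\hbox{uniformly for }\ell\in[\ell_1,\ell_2],
\end{equation}
and that for all $\nu$ large enough, depending on $t$,
\begin{equation}\label{cl2}
\big(\lambda^\nu(t,\ell)-\dot y(t)\big)\,\partial_\ell\Gamma^\nu(t,\ell)~\ge~\kappa
\qquad\hbox{for a.e. }\ell\in[\ell_1,\ell_2].
\end{equation}

Let $x'<y(t)<x''$ be points where (\ref{ae}) holds. By (\ref{k2}), for large $\nu$ we have
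$D^\nu(t,x')<\ell_1$ and $D^\nu(t,x'')>\ell_2$. Hence $x'<X^\nu(t,\ell)\le x''$, which proves
(\ref{cl1}).

If the label $\ell$ lies in a 2-wave, then $\lambda^\nu-\dot y\ge\lambda^\nu\ge\kappa$ and
$\partial_\ell\Gamma^\nu\ge1$. Thus (\ref{cl2}) holds.

If it lies in a 1-wave, let $w$ be the left limit of $v^\nu(t,\cdot)$ at $X^\nu(t,\ell)$.
Then $\lambda^\nu\le-c(w)$. This is an equality inside a rarefaction, and follows from
(\ref{lax}) at a shock of $U^\nu$. Moreover,
$$|h(w)-h(v_-(t))|~\le~\big(\ell_2-D^\nu(t,x')\big)+\big|h(v^\nu(t,x'))-h(v_-(t))\big|.$$
By (\ref{k2}), the right hand side is smaller than $\kappa$ if $x'$ is close to $y(t)$ and
$\nu$ is large. Then (\ref{k1}) gives $\lambda^\nu-\dot y\le-\kappa$. Since
$\partial_\ell\Gamma^\nu\le-1$, we again obtain (\ref{cl2}).

STEP 3. Fix a point of density of $\cal T$. On a neighborhood of this point, the left hand
side of (\ref{cl2}) is bounded in absolute value by a constant $C_0$, for all $t,\ell,\nu$.
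We can thus choose a function $\chi\in C^1_c(]0,\infty[)$, $\chi\ge0$, supported in this
neighborhood, such that
$$\omega~\doteq~\kappa\int_{\cal T}\chi\,dt-C_0\int_{\R\setminus{\cal T}}\chi\,dt~>~0.$$
Take $\zeta\in C^1_c(]-1,1[)$ with $0\le\zeta\le\zeta(0)=1$. For $\ve>0$, set
$$\vp(t,x)=\chi(t)\,\zeta\Big(\frac{x-y(t)}{\ve}\Big),\qquad\quad
{\cal I}^\nu=\int\!\!\int_{\ell_1}^{\ell_2}\vp(t,X^\nu)\,(\lambda^\nu-\dot y)\,
\partial_\ell\Gamma^\nu\,d\ell\,dt\,.$$
The integrand is understood to be zero for $\ell>V^\nu(t)$. By (\ref{cl1}), (\ref{cl2}) and
Fatou's lemma,
\begin{equation}\label{low}
\liminf_{\nu\to\infty}{\cal I}^\nu~\ge~(\ell_2-\ell_1)\,\omega\,.
\end{equation}

On the other hand, consider $g^\nu=g^\nu_{\ell_2}-g^\nu_{\ell_1}$. The measure
$\partial_xg^\nu(t,\cdot)$ is the image under $X^\nu(t,\cdot)$ of the measure
$\partial_\ell\Gamma^\nu\,d\ell$ on $[\ell_1,\ell_2]$. Inside each strip, $g^\nu$ is
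self-similar around each mesh point, so that $\partial_tg^\nu=-\lambda^\nu\partial_xg^\nu$.
Integrating by parts on each strip we obtain
$${\cal I}^\nu=\int\!\!\int g^\nu\,(\vp_t+\dot y\,\vp_x)\,dx\,dt
+\sum_{n\ge1}\int\big[g^\nu(t_n+,x)-g^\nu(t_n-,x)\big]\,\vp(t_n,x)\,dx\,.$$
Since $\vp_t+\dot y\,\vp_x=\chi'\zeta$ and $|g^\nu|\le MV_0$, the first term is at most
$2\ve MV_0\|\chi'\|_{{\bf L}^1}$. By (\ref{gj}), the second term differs from
$\E^\nu(g_{\ell_2},\vp)-\E^\nu(g_{\ell_1},\vp)$ by at most $64\,\ve MV_0\|\chi\|_\infty$.
Using (\ref{err}) we conclude that
$$\limsup_{\nu\to\infty}{\cal I}^\nu~\le~C\ve\,,$$
with $C$ independent of $\ve$. For $\ve$ small this contradicts (\ref{low}).

If instead $0<\dot y<c(v_+)$ on a set of positive measure, we choose $\ell_1<\ell_2$ just
below $D_+(t)$, and use right limits and the point $x''$ in Step 2. For these labels the
2-waves satisfy $\lambda^\nu-\dot y\ge\kappa$, and the 1-waves satisfy
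$\lambda^\nu-\dot y\le-\kappa$. Thus (\ref{cl1}) and (\ref{cl2}) hold again, and Step 3
yields the same contradiction. This completes the proof of Theorem 1.
\endproof

{\bf Remark 2.} The solution also satisfies the energy inequality $\eta_t+(up)_x\le0$,
where $\eta=u^2/2-\int^vp$. Indeed, by the chain rule for BV functions, this measure is
concentrated on the jump set. At a jump with $v=a$ ahead and $v=b$ behind, its density with
respect to $dt$ is
$$S(a,b)\int_a^b\big(S^2(a,\xi)-S^2(a,b)\big)(\xi-a)\,d\xi\,,$$
which is nonpositive by (\ref{liu}).

\section{Hardening materials}

{\bf Proof of Theorem 2.} On $[v_1,v_2]$ the concave function $1/c$ attains its maximum at
$v_0$. We continue it beyond $v_1$ and $v_2$ along its tangent lines, as long as these remain
positive. This defines a new $C^2$ pressure law, which agrees with $p$ on $[v_1,v_2]$ and
satisfies (H1) and (H2). We will show that, for the new law, the region
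$$\Omega=\{(v,u)\,;\ |h(v)|+|u|\le R\}$$
is invariant for the Riemann problem. The Glimm approximations then take values in
$\Omega$, where the two laws agree, and the result follows from Theorem 1. By Lemma 1(i),
the constant $M$ in (\ref{main}) can then be computed on $[v_1,v_2]$.

For a wave with $v=a$ ahead and $v=b$ behind, set $e=W(a,b)-(h(b)-h(a))$. Suppose $e>0$.
By (\ref{W}), $b>a$ and $S(\xi,b)>c(\xi)$ for some $\xi<b$. Then (\ref{geo}) gives
$c(b)>c(\xi)$. Since $c$ is non-increasing for $v\le v_0$, this implies $b>v_0$, that is,
$h(b)>0$. In the same way, $e<0$ implies $h(b)<0$.

Now let $U_l,U_r\in\Omega$. The middle state of the Riemann solution satisfies
$$\hat h-\hat u=h_l-u_l-e_1\,,\qquad\qquad \hat h+\hat u=h_r+u_r-e_2\,,$$
where $e_1,e_2$ refer to the two waves. If $\hat h\ge0$, then $e_1,e_2\ge0$ and hence
$\hat h\pm\hat u\le R$. If $\hat h\le0$, then $e_1,e_2\le0$ and hence
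$\hat h\pm\hat u\ge-R$. In both cases the middle state lies in $\Omega$.

Finally, each rarefaction starts from $U_l$ or from $U_r$, and $c$ decreases strictly along
it. Hence $|h|$ decreases, while $u$ changes at the same rate as $h$. Therefore $|h|+|u|$
does not increase, and these states also lie in $\Omega$.
\endproof

{\bf Example 1.} After a rescaling, plane shear waves in a Gent material \cite{CC,Ge} are
described by (\ref{ps}) with
$$-p(v)=\frac{v}{1-v^2}\,,\qquad\qquad I=\,]-1,1[\,.$$
Here $p''$ changes sign at the origin, and
$$\frac1c=\frac{1-v^2}{\sqrt{1+v^2}}\,,\qquad\qquad
\Big(\frac1c\Big)''=-\frac{3(1-v^2)}{(1+v^2)^{5/2}}<0\,.$$
Moreover, $h$ diverges logarithmically as $v\to\pm1$. Theorem 1 therefore applies to all BV
data with $\sup|\bar v|<1$. In particular, the strain stays away from its limiting values,
uniformly in time.

{\bf Example 2.} The assumption (H1) is preserved under sums of pressure laws, because
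$(z_1^{-2}+z_2^{-2})^{-1/2}$ is concave and increasing in each variable for $z_1,z_2>0$.
Hence Theorem 1 applies to
$$-p(v)=v+\frac{2v}{1-v^2}=\frac{v(3-v^2)}{1-v^2}\,,$$
the usual Pad\'e approximation of the inverse Langevin function. It also applies to
$-p(v)=\tan v$, for which $1/c=\cos v$.

{\bf Example 3.} If $p\in C^3$, $p''(v_0)=0$ and $p'''(v_0)<0$, then (\ref{bak}) holds
strictly at $v_0$. Thus Theorem 2 applies for some $R>0$. For the cubic law $-p(v)=v+v^3$,
the function $1/c=(1+3v^2)^{-1/2}$ is concave for $|v|\le1/\sqrt6$. We obtain a global
admissible BV solution for all BV data such that
$$|h(\bar v)|+|\bar u|~\le~\int_0^{1/\sqrt6}\sqrt{1+3\xi^2}\,d\xi\,.$$
The bounds (\ref{main}) hold with $M=\sqrt{3/2}$, however large $V_0$ may be.

\section{Concluding remarks}

\subsection{The role of the concavity assumption.}

Let $p\in C^3$ violate (H1). Then $\TV\{h(v)\}$ increases along some exact admissible
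solution. For convex $p$, this amplification was computed in \cite{BCZ,BCZZ}. In our
notation the argument is as follows.

There is an interval where $(1/c)''>0$ and $c'\ne0$. Take $a,b$ in this interval with
$c(a)<c(b)$. The shock with $a$ ahead and $b$ behind is admissible, and the inequality
(\ref{geo}) is strictly reversed. By (\ref{Z}), the quantities $A=-\partial_\alpha\Phi$ and
$B=\partial_\beta\Phi$ at $(\alpha,\beta)=(h(a),h(b))$ now satisfy $A>B$.

Let this be a 1-shock, and let it cross a small 2-shock having $h=\alpha$ ahead and
$h=\alpha+\ve$ behind, where $\ve$ has the sign of $\beta-\alpha$. Writing
$\hat h=\beta+\ve'$, the equation (\ref{RP}) becomes
$$\Phi(\alpha,\alpha+\ve)+\Phi(\alpha,\beta)=
\Phi(\alpha+\ve,\beta+\ve')+\Phi(\beta,\beta+\ve').$$
Hence
$$\ve'=\frac{1+A}{1+B}\,\ve+o(\ve).$$
Both outgoing waves are admissible shocks, and $\TV\{h(v)\}$ increases by
$2(|\ve'|-|\ve|)>0$. The monotonicity of this functional is thus decided by (H1), and not by
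the convexity of $p$.

\subsection{Open questions.}

The inequality (\ref{geo}) is L\"owner's condition for $-p$ to be a monotone function of
$2\times2$ Hermitian matrices \cite{Do}. It fails for $p=v^{-\gamma}$ with $\gamma>1$, and for
the cubic law at large strains. For these laws our method gives no BV bound for general
large data. As argued in \cite{BCZ}, for a polytropic gas such a bound would have to use more
than the strengths of the interacting waves. Under (H1) and (H2), it would be of interest to
prove that the solutions constructed here are unique and depend continuously on the data.

\end{document}
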